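\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\renewcommand{\d}{\mathrm d}
\newcommand{\D}{\mathsf D}
\newcommand{\Ent}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Exact small ball asymptotics]{Exact small ball asymptotics and the Onsager--Machlup problem for stochastic reaction--diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ solve the system
\[
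\partial_tu=\partial_x^2u+f(u)+\dot W
\]
on a bounded interval with Dirichlet boundary condition, where $\dot W$ is space-time white noise. For every path $h$ of finite action, we determine the probability that $u$ stays uniformly within $\eps$ of $h$, up to a factor that tends to $1$ as $\eps\to0$. Its logarithm contains the Freidlin--Wentzell action of $h$, but also a divergent term $-\gamma_0\eps^{-2}\iint\dv f(h)$ with a universal constant $\gamma_0>0$. Consequently, the Onsager--Machlup functional in the supremum norm exists if and only if $f$ has constant divergence, and the stochastic Allen--Cahn equation has no most probable path. We also show that the conditioned solution converges, after rescaling, to a stationary field that depends on neither $f$ nor $h$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $b,T>0$ and an integer $n\ge1$, and put $\Gamma=(0,T)\times(0,b)$. We study the $\R^n$-valued equation
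\begin{equation}\label{eq:SHE}
\begin{cases}
\partial_tu=\partial_x^2u+f(u)+\dot W,&(t,x)\in\Gamma,\\
u(t,0)=u(t,b)=0,&0<t<T,\\
u(0,x)=u_0(x),&0<x<b.
\end{cases}
\end{equation}
Here $f\in C^3(\R^n;\R^n)$, $u_0\in H^1_0((0,b);\R^n)$, and the components of $\dot W$ are independent space-time white noises. The equation has a unique continuous mild solution up to a possible explosion time \cite{Walsh}. Our subject is the tube probability
\[
\pi_\eps(h)=\P\Big\{\sup_{(t,x)\in\Gamma}|u(t,x)-h(t,x)|\le\eps\Big\},
\]
where $|\cdot|$ is the Euclidean norm and the event includes the absence of explosion. The center $h$ ranges over the set $\mathcal A$ of functions with $h,\partial_th,\partial_xh,\partial_x^2h\in L^2(\Gamma)$ that satisfy the initial and boundary conditions in \eqref{eq:SHE}. Such functions are continuous on $\overline\Gamma$. They are the paths for which the Freidlin--Wentzell action \cite{FJ}
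\[
I(h)=\frac12\int_\Gamma|\partial_th-\partial_x^2h-f(h)|^2\,\d t\,\d x
\]
is finite.

The order of magnitude of $\log\pi_\eps$ has been found for several stochastic heat equations. Athreya, Joseph and Mueller \cite{AJM} proved $-\log\pi_\eps(h)\asymp\eps^{-6}$ for systems on the circle, allowing multiplicative noise with a small Lipschitz constant. They asked whether $\eps^6\log\pi_\eps(0)$ converges \cite[Remark 1.1(c)]{AJM}. Hu and Lee \cite{HL} treated the linear equation on a bounded $C^2$ domain in $\R^d$, with noise of spatial covariance $(-\Delta)^{-\alpha}$. Using strong local nondeterminism, they obtained the order $\eps^{-Q}$, where $Q=(d+2)/(\alpha-d/2+1)$, for $\alpha>0$ and $d/2-1<\alpha<d/2$. White noise on an interval corresponds to $d=1$, $\alpha=0$ and $Q=6$. Colored multiplicative noise is studied in \cite{C22,C26}, and H\"older seminorms in \cite{FJK}. A small ball constant for the solution observed at one spatial point is obtained in \cite{KKM}.

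Estimates on this scale see neither the drift $f$ nor the center $h$. To decide which of two paths is more likely, one needs $\log\pi_\eps(h)$ up to an error $o(1)$. This is the problem of Onsager and Machlup \cite{OM}. For a diffusion $\d X=f(X)\,\d t+\d B$ in $\R^n$, the tube probability is asymptotic to a factor that does not depend on $h$, times
\begin{equation}\label{eq:classical}
\exp\Big(-\frac12\int_0^T|\dot h-f(h)|^2\,\d t-\frac12\int_0^T\dv f(h)\,\d t\Big);
\end{equation}
see \cite[Chapter VI]{IW}. Minimizers of the functional in the exponent are called most probable paths.

In infinite dimensions the divergence becomes a trace. Elliptic equations were treated by Dembo and Zeitouni \cite{DZ}, and by Mayer-Wolf and Zeitouni \cite{MZ}, who went beyond the trace class and found degenerate as well as nondegenerate limits. Degenerate limits also occur for the $\Phi^4_3$ measure \cite{GS}. For evolution equations, Bardina, Rovira and Tindel \cite{BRT} proved an analogue of \eqref{eq:classical} in the $L^2$ norm under a trace condition; see also \cite{HD}. The derivative of a local nonlinearity is a multiplication operator, which is not of trace class unless it vanishes. To our knowledge the problem has remained open for \eqref{eq:SHE}, even for the Allen--Cahn drift $f(u)=u-u^3$.

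In this paper we solve both problems for \eqref{eq:SHE}, by finding an asymptotic equivalent of $\pi_\eps(h)$.

\subsection{Main results}

In the first theorem, $\Delta$ and $\dv$ act on the variable in $\R^n$.

\begin{theorem}[Exact tube asymptotics]\label{thm:main}
There are real constants $\kappa_0,\dots,\kappa_3$ and $\gamma_0,\gamma_1,\gamma_2$, depending only on $n$, with $\kappa_0>0$ and $\gamma_0\ge n/(16\pi^2)$, such that for every $h\in\mathcal A$, as $\eps\to0^+$,
\begin{equation}\label{eq:main}
\begin{split}
-\log\pi_\eps(h)={}&\frac{\kappa_0bT}{\eps^6}+\frac{\kappa_1T}{\eps^4}+\frac1{\eps^2}\Big(\kappa_2b+\gamma_0\int_\Gamma(\dv f)(h)\Big)\\
&+I(h)+\gamma_2\int_\Gamma(\Delta\dv f)(h)+\gamma_1T(\dv f)(0)+\kappa_3+o(1).
\end{split}
\end{equation}
\end{theorem}

In particular, the small ball constant exists. A comparison with \eqref{eq:classical} shows that the tube cuts off the infinite trace at $2\gamma_0\eps^{-2}$ modes per unit length. When this counterterm is removed, what remains is the renormalized Onsager--Machlup functional $I(h)+\gamma_2\int_\Gamma(\Delta\dv f)(h)$. Without renormalization, we have the following dichotomy.

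\begin{theorem}[The Onsager--Machlup problem]\label{thm:OM}
Let $h\in\mathcal A$.
\begin{enumerate}
\item If $\dv f$ is constant, then $\pi_\eps(h')/\pi_\eps(h)\to e^{I(h)-I(h')}$ for all $h'\in\mathcal A$.
\item If $\dv f$ is not constant, then there is $h'\in\mathcal A$, equal to $h$ outside a compact subset of $\Gamma$, such that $\eps^2\log(\pi_\eps(h')/\pi_\eps(h))$ has a nonzero limit.
\item If $(\dv f)(h(z))>\inf_{\R^n}\dv f$ for some $z\in\Gamma$, then $h'$ can be chosen so that the limit in \textup{(2)} is positive.
\end{enumerate}
\end{theorem}

Thus a scalar equation has an Onsager--Machlup functional in the supremum norm only when it is affine. For the Allen--Cahn equation, (3) applies to every $h$. Each path is then exponentially less likely than some other path with the same initial and terminal profiles, so there is no most probable transition path.

Our last theorem says that conditioning on a thin tube erases the drift. Let $Z$ be the solution of \eqref{eq:SHE} with $f=0$ and $u_0=0$.

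\begin{theorem}[The conditioned solution]\label{thm:cond}
Let $h\in\mathcal A$, and let $\P_\eps$ denote $\P$ conditioned on $\|u-h\|_\infty\le\eps$. The law of $u-h$ under $\P_\eps$ has relative entropy $o(1)$ with respect to the law of $Z$ conditioned on $\|Z\|_\infty\le\eps$. Moreover, there is a stationary continuous random field $v_*$ on $\R^2$, whose law depends only on $n$, such that for every $(t_0,x_0)\in\Gamma$ the field
\[
(t,x)\mapsto\eps^{-1}(u-h)(t_0+\eps^4t,\,x_0+\eps^2x)
\]
converges in law under $\P_\eps$ to $v_*$, for the topology of locally uniform convergence.
\end{theorem}

The constants in \eqref{eq:main} are given by expectations of $v_*$, its drift, and their analogues in half-planes and quarter-planes. We do not compute them. Multiplicative noise and the colored noise of \cite{HL} are not covered.

We now describe the proof. After rescaling, the tube has radius $1$ and lies over a rectangle of area $bT\eps^{-6}$. By F\"ollmer's entropy identity \cite{Follmer,Lehec}, which also underlies the formula of \cite{BD}, the Gaussian tube probability is determined by the least cost of an adapted drift that keeps the field in the tube. The constraint is pointwise and convex, so we regard this as an obstacle problem for random fields. Testing it with pointwise convex combinations gives a Caccioppoli inequality. This does not control slowly varying displacements. Those are excluded by a Poincar\'e inequality, which holds because the conditioned field comes close to the wall very often. The two inequalities show that the optimal drift depends only weakly on distant parts of the boundary. They also show that first order perturbation theory in $f$ is exact up to $o(1)$. Convexity of a control problem was used before to construct infinite volume limits, by Barashkov and Gubinelli \cite{BG} in the exponential model of quantum field theory.

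Section \ref{s:pre} sets up the control problem. Sections \ref{s:cacc} and \ref{s:poin} contain the Caccioppoli and Poincar\'e inequalities. In Section \ref{s:local} we prove locality and treat the linear equation. The three theorems are proved in Section \ref{s:proofs}.

\subsection{Notation}

Points of $\R^2$ are written $z=(t,x)$. A \emph{rectangle} is a product of two open intervals. A \emph{box of size $r$} is a rectangle $(t,t+r^2)\times(x,x+r)$, and
\[
Q_r(z)=(t-r^2,t+r^2)\times(x-r,x+r).
\]
We write $L=\partial_t-\partial_x^2$ and $\D\varphi=(\varphi_t,\varphi_{xx})$, where the subscripts $t$ and $x$ denote derivatives. The closed unit ball of $\R^n$ is $\B$, the pathwise supremum norm is $\|\cdot\|_\infty$, and $\Ent(\cdot\,|\,\cdot)$ is relative entropy. For random fields,
\[
\ip\varphi\psi_A=\E\int_A\varphi\cdot\psi,\qquad\|\varphi\|_A^2=\ip\varphi\varphi_A,
\]
and we omit $A$ when it is clear. The constants $c,C>0$ and those implied by $\lesssim$ depend only on $n$. From Proposition \ref{prop:linear} on they may also depend on $b$ and $T$, and in Section \ref{s:proofs} on $f$ and $h$.

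\section{Preliminaries}\label{s:pre}

\subsection{The heat operator}

Let $\Lambda$ be a bounded rectangle. Let $\mathcal W(\Lambda)$ be the space of $\R^n$-valued functions with $\varphi,\varphi_t,\varphi_x,\varphi_{xx}\in L^2(\Lambda)$. It embeds compactly in $C(\overline\Lambda)$. Let $\mathcal W_0(\Lambda)$ be the subspace of functions that vanish on the initial side and on the two lateral sides. Then $L:\mathcal W_0(\Lambda)\to L^2(\Lambda)$ is an isomorphism \cite{LSU}, whose inverse we call $G_\Lambda$. Integration by parts gives
\begin{equation}\label{eq:maxreg}
\int_\Lambda|\D\varphi|^2\le\int_\Lambda|L\varphi|^2,\qquad\varphi\in\mathcal W_0(\Lambda).
\end{equation}
If $\varphi\in\mathcal W(\Lambda)$ vanishes on the lateral sides, then $\int|\varphi_x|^4=-\int\varphi\cdot(|\varphi_x|^2\varphi_x)_x$, and hence
\begin{equation}\label{eq:GN}
\int_\Lambda|\varphi_x|^4\le9\|\varphi\|_\infty^2\int_\Lambda|\varphi_{xx}|^2.
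\end{equation}
The kernel of $\D$ consists of the affine functions of $x$. By the compact embedding and scaling, for every box $Q$ of size $r$ and every $\varphi\in\mathcal W(Q)$ there is an affine function $\ell(x)$ with
\begin{equation}\label{eq:sob}
\sup_Q|\varphi-\ell|^2\lesssim r\int_Q|\D\varphi|^2.
\end{equation}

\subsection{Gaussian measures}

Let $\xi$ be an $\R^n$-valued space-time white noise with respect to a filtration $(\mathcal F_t)$, which may be larger than the one it generates. When several rectangles are compared, we use a single noise on $\R^2$. Let $Z_\Lambda$ be the mild solution of $LZ_\Lambda=\xi$ in $\Lambda$ with zero initial and lateral values. Its law $\nu_\Lambda$ is a centered Gaussian measure on $C(\overline\Lambda;\R^n)$. The Cameron--Martin space is $\mathcal W_0(\Lambda)$, with the norm $(\int|L\varphi|^2)^{1/2}$. Set
\[
K=\{\varphi:\|\varphi\|_\infty\le1\},\qquad\Phi(\Lambda)=-\log\nu_\Lambda(K)<\infty,\qquad\mu_\Lambda=\nu_\Lambda(\,\cdot\mid K).
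\]
We use three standard facts \cite{Bog}: the log-concavity of $\nu_\Lambda$, Anderson's inequality, and the shift inequality
\begin{equation}\label{eq:shift}
\nu_\Lambda(K+\varphi)\ge\exp\Big(-\frac12\int_\Lambda|L\varphi|^2\Big)\nu_\Lambda(K),\qquad\varphi\in\mathcal W_0(\Lambda).
\end{equation}
For $\rho>0$, the field $\rho^{-1}Z_\Lambda(\rho^4t,\rho^2x)$ solves the same problem in a dilated rectangle, with the white noise $\rho^3\xi(\rho^4t,\rho^2x)$.

The sine expansion gives $\E|Z_\Lambda(t,x)-Z_\Lambda(s,y)|^2\lesssim|t-s|^{1/2}+|x-y|$, uniformly in $\Lambda$. By Dudley's bound, there is $r_*\in(0,1)$ such that $\E\|Z_\Lambda\|_\infty\le1/2$ whenever $\Lambda$ lies in some $Q_{2r_*}(z)$. Thus
\begin{equation}\label{eq:small}
\Phi(\Lambda)\le\log2\qquad\text{if }\Lambda\subset Q_{2r_*}(z).
\end{equation}

\subsection{The control problem}

A \emph{control} on $\Lambda$ is a progressively measurable process $w$ with $\|w\|_\Lambda<\infty$. Its \emph{field} is $v=Z_\Lambda+G_\Lambda w$. The control is \emph{admissible} if $\|v\|_\infty\le1$ a.s. The next lemma is due to F\"ollmer \cite{Follmer}; see \cite[Proposition 1 and Theorem 2]{Lehec}. We recall the argument, which is the same for white noise as for Brownian motion.

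\begin{lemma}\label{lem:follmer}
\textup{(a)} If the field of a control $w$ lies a.s.\ in a Borel set $A$, and $\mathsf m$ is its law, then $\nu_\Lambda(A)>0$ and
\[
-\log\nu_\Lambda(A)+\Ent\big(\mathsf m\,\big|\,\nu_\Lambda(\,\cdot\mid A)\big)\le\tfrac12\|w\|_\Lambda^2.
\]
\textup{(b)} Let $E$ be an event of positive probability determined by $\xi|_\Lambda$. Under $\P(\,\cdot\mid E)$, there is a progressively measurable $\beta$ such that $\xi-\beta$ is a white noise on $\Lambda$ for the filtration generated by $\xi|_\Lambda$, and $\frac12\|\beta\|_\Lambda^2\le-\log\P(E)$.
\end{lemma}

\begin{proof}
The left side in (a) is $\Ent(\mathsf m\,|\,\nu_\Lambda)$. If $\int_\Lambda|w|^2$ is bounded, Girsanov's theorem gives a measure $\P'$ under which $\xi+w$ is a white noise, with $\Ent(\P\,|\,\P')=\frac12\|w\|^2$. Taking image measures gives (a). The general case follows by stopping and by the lower semicontinuity of entropy.

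For (b), represent the martingale $M_t=\P(E\mid\mathcal F_t)/\P(E)$, in the filtration of $\xi|_\Lambda$, as a stochastic integral. Let $\beta$ be the integrand divided by $M$. Under $\P(\,\cdot\mid E)$, the process $M$ stays positive, $\xi-\beta$ is a white noise by Girsanov's theorem, and $\log M_t$ is a local martingale plus $\frac12\int^t\!\int|\beta|^2$. Since $M\le1/\P(E)$, the bound follows by stopping and taking expectations.
\end{proof}

Convexity turns the weak solution in (b) into a strong one; compare \cite{FUZ}.

\begin{proposition}\label{prop:opt}
There is a unique admissible control $w_\Lambda$ of least norm. It is a nonanticipating function of $\xi|_\Lambda$, its field $v_\Lambda$ has law $\mu_\Lambda$, and $\frac12\|w_\Lambda\|^2=\Phi(\Lambda)$. Every admissible control $w$ satisfies
\begin{equation}\label{eq:VI}
\ip{w_\Lambda}{w-w_\Lambda}\ge0.
\end{equation}
For every orthogonal matrix $O$, the pair $(Ov_\Lambda,Ow_\Lambda)$ has the same law as $(v_\Lambda,w_\Lambda)$.
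\end{proposition}

\begin{proof}
By Lemma \ref{lem:follmer}(a), every admissible $w$ has $\frac12\|w\|^2\ge\Phi(\Lambda)$, and equality forces its field to have law $\mu_\Lambda$. Apply part (b) to $E=\{Z_\Lambda\in K\}$. Under the conditioned measure, $\beta$ is an admissible control for the noise $\tilde\xi=\xi-\beta$, and $\frac12\|\beta\|^2\le\Phi(\Lambda)$.

Let $\bar\beta$ be the conditional expectation of $\beta$ given $\tilde\xi$. The part of $\tilde\xi$ after time $t$ is independent of $\mathcal F_t$, so $\bar\beta$ has a version that is a nonanticipating function of $\tilde\xi$. Its field is the conditional expectation of the field of $\beta$. By Jensen's inequality, $\bar\beta$ is admissible and $\|\bar\beta\|\le\|\beta\|$. The same function of the noise therefore defines an admissible control with $\frac12\|w_\Lambda\|^2=\Phi(\Lambda)$ on any filtered space.

The admissible controls form a convex subset of a Hilbert space. This gives uniqueness and \eqref{eq:VI}. Finally, $Ow_\Lambda$ is the optimal control for the noise $O\xi$.
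\end{proof}

By uniqueness, the law of $(v_\Lambda,w_\Lambda)$ is also covariant under translations of $\Lambda$ and under the reflection $x\mapsto-x$.

\section{A Caccioppoli inequality}\label{s:cacc}

For given $z$ and $R>0$, fix $\zeta\in C_c^\infty(Q_{2R}(z))$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_R(z)$, such that $|\zeta_x|\lesssim R^{-1}$ and $|\D\zeta|\lesssim R^{-2}$.

\begin{proposition}\label{prop:cacc}
Let $\Lambda,\Lambda'$ be bounded rectangles and $z\in\overline\Lambda$. Suppose that
\[
U:=\Lambda\cap Q_{2R}(z)=\Lambda'\cap Q_{2R}(z).
\]
Let $w,w'$ be admissible controls on $\Lambda,\Lambda'$, with fields $v,v'$, and put $\delta=v-v'$ on $U$. Then $\zeta^2\delta$, extended by zero, belongs to $\mathcal W_0(\Lambda)$ and to $\mathcal W_0(\Lambda')$, and
\begin{equation}\label{eq:glue}
\|L(\zeta^2\delta)\|_U^2\lesssim\|w-w'\|_U^2+R^{-4}\|\delta\|_U^2.
\end{equation}
If $w=w_\Lambda$ and $w'=w_{\Lambda'}$, then
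\begin{equation}\label{eq:cacc}
\|\D\delta\|^2_{\Lambda\cap Q_R(z)}\lesssim R^{-4}\|\delta\|_U^2.
\end{equation}
\end{proposition}

\begin{proof}
A side of $\Lambda$ that meets $Q_{2R}(z)$ coincides there with a side of $\Lambda'$ of the same kind. The function $Z_\Lambda-Z_{\Lambda'}$ solves the homogeneous heat equation in $U$, and it vanishes on these initial and lateral sides. By local estimates for the heat equation, it is smooth on $\overline U\cap\operatorname{supp}\zeta$, with derivatives bounded by deterministic multiples of its supremum. Since $\delta=Z_\Lambda-Z_{\Lambda'}+G_\Lambda w-G_{\Lambda'}w'$, the functions $\zeta^2\delta$ and $\zeta^4\delta$ belong to $\mathcal W_0(\Lambda)$ and $\mathcal W_0(\Lambda')$, and their images under $L$ are controls. Also, $L\delta=w-w'$ in $U$.

Put $X=\|L(\zeta^2\delta)\|^2$ and $Y=R^{-4}\|\delta\|^2$. The product rule gives
\[
L(\zeta^2\delta)=\zeta^2L\delta+E_1,\qquad L(\zeta^4\delta)=\zeta^2(\zeta^2L\delta+E_2),
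\]
where $|E_1|+|E_2|\lesssim R^{-2}|\delta|+R^{-1}\zeta|\delta_x|$. Integrating by parts in $x$, we find
\[
\int_U\zeta^2|\delta_x|^2=-\int_U\delta\cdot(\zeta^2\delta)_{xx}+\frac12\int_U(\zeta^2)_{xx}|\delta|^2.
\]
Together with \eqref{eq:maxreg}, this yields
\begin{equation}\label{eq:errors}
\|E_1\|^2+\|E_2\|^2\lesssim Y+\sqrt{XY}.
\end{equation}
Hence $X\lesssim\|\zeta^2L\delta\|^2+Y+\sqrt{XY}$, which implies \eqref{eq:glue}.

Now suppose that both controls are optimal. The function $v-\zeta^4\delta=(1-\zeta^4)v+\zeta^4v'$ takes values in $\B$. So $w-L(\zeta^4\delta)$ is admissible on $\Lambda$, and \eqref{eq:VI} gives $\ip w{L(\zeta^4\delta)}\le0$. In the same way, $w'+L(\zeta^4\delta)$ is admissible on $\Lambda'$, and $\ip{w'}{L(\zeta^4\delta)}\ge0$. Subtracting,
\[
\ip{\zeta^2L\delta}{\zeta^2L\delta+E_2}=\ip{L\delta}{L(\zeta^4\delta)}\le0.
\]
Therefore $\|\zeta^2L\delta\|\le\|E_2\|$. By \eqref{eq:errors}, $X\lesssim Y+\sqrt{XY}$, so $X\lesssim Y$. Applying \eqref{eq:maxreg} to $\zeta^2\delta$ proves \eqref{eq:cacc}.
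\end{proof}

\begin{corollary}\label{cor:energy}
For every bounded rectangle $\Lambda$, $z\in\R^2$ and $R\ge1$,
\[
\|w_\Lambda\|^2_{\Lambda\cap Q_R(z)}\lesssim R^3.
\]
\end{corollary}

\begin{proof}
For $z\in\Lambda$, apply \eqref{eq:cacc} with radius $r_*$ and $\Lambda'=\Lambda\cap Q_{2r_*}(z)$. Since $|\delta|\le2$, and $\|w_{\Lambda'}\|^2\le2\log2$ by \eqref{eq:small}, we get $\|w_\Lambda\|_{\Lambda\cap Q_{r_*}(z)}\lesssim1$. The general case follows by covering.
\end{proof}

\section{A Poincar\'e inequality}\label{s:poin}

\subsection{Contact with the wall}

We first show that on a large box, the conditioned field leaves no room for a small translation in any direction.

\begin{lemma}\label{lem:contact}
There are $\eta\in(0,1]$ and $c>0$ with the following property. If $Q$ is a box of size $r\ge1$ in a bounded rectangle $\Lambda$, $\theta\in\R^n$ is a unit vector, and $0<s\le1$, then
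\[
\P\big\{|v_\Lambda+s\theta|\le1+\eta s\text{ on }Q\big\}\le\exp(-csr^3).
\]
\end{lemma}

\begin{proof}
For a closed convex set $\mathcal C\subset\R^n$, define
\[
P(\mathcal C)=\frac{\P\{Z_\Lambda\in\mathcal C\text{ on }Q,\ Z_\Lambda\in\B\text{ on }\Lambda\setminus Q\}}{\nu_\Lambda(K)}.
\]
Then $P(\B)=1$, and $\log P$ is concave under Minkowski combinations, because $\nu_\Lambda$ is log-concave.

\emph{Step 1.} Fix $\psi\in C_c^\infty((0,1)^2)$ with $\psi\ge0$ and $\max\psi=3$, and put $q=\exp(-\frac12\int|L\psi|^2)$. Place $k\ge r^3/4$ translates $\psi_1,\dots,\psi_k$ of $\psi$ in disjoint unit squares of $Q$. The $2^k$ sets $K+\theta\sum_{j\in J}\psi_j$, $J\subset\{1,\dots,k\}$, are pairwise disjoint, since their centers are at distance $3$. Summing \eqref{eq:shift} over $J$ gives
\begin{equation}\label{eq:gain}
P(\B+[0,3]\theta)\ge(1+q)^k\ge\exp(c_1r^3).
\end{equation}

\emph{Step 2.} Let $z$ be the center of $Q$, so that $Q\subset Q_r(z)$, and put $\Lambda'=\Lambda\cap Q_{2r}(z)$. By scaling and Corollary \ref{cor:energy}, there is a control $w'$ on $\Lambda'$ with $\|w'\|^2\lesssim r^3$ whose field satisfies $\|v'\|_\infty\le1/2$. Put $\delta=v_\Lambda-v'$, and take $\zeta$ as in Section \ref{s:cacc} with $R=r$. The field of the control $w_\Lambda-L(\zeta^2\delta)$ is $(1-\zeta^2)v_\Lambda+\zeta^2v'$. It is bounded by $1$ on $\Lambda$ and by $1/2$ on $Q$. The control equals $w_\Lambda$ outside $\Lambda'$, so \eqref{eq:glue} and Corollary \ref{cor:energy} give
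\[
\tfrac12\|w_\Lambda-L(\zeta^2\delta)\|^2\le\Phi(\Lambda)+C_1r^3.
\]
By Lemma \ref{lem:follmer}(a), $P(\frac12\B)\ge\exp(-C_1r^3)$. Concavity of $\rho\mapsto\log P(\rho\B)$ now implies
\begin{equation}\label{eq:loss}
P((1+a)\B)\le\exp(2aC_1r^3),\qquad a>0.
\end{equation}

\emph{Step 3.} Let $\eta=1\wedge c_1/(16C_1)$ and $\mathcal C=\{y\in\B:|y+s\theta|\le1+\eta s\}$. The probability in the lemma equals $P(\mathcal C)$. Put $\tau=s/4$. For $y\in\mathcal C$, $y'\in\B$ and $a\in[0,3]$,
\[
(1-\tau)y+\tau(y'+a\theta)=(1-\tau)(y+s'\theta)+\tau y',\qquad s'=\frac{\tau a}{1-\tau}\in[0,s].
\]
The point $y+s'\theta$ lies between $y$ and $y+s\theta$, so its norm is at most $1+\eta s$. Thus $(1-\tau)\mathcal C+\tau(\B+[0,3]\theta)\subset(1+\eta s)\B$. By concavity, \eqref{eq:gain} and \eqref{eq:loss},
\[
(1-\tau)\log P(\mathcal C)\le2\eta sC_1r^3-\tau c_1r^3\le-c_1sr^3/8.\qedhere
\]
\end{proof}

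\subsection{Displacements inside the tube}

The next inequality has no affine function on its left side, in contrast with \eqref{eq:sob}.

\begin{proposition}\label{prop:poin}
There is $r_0\ge2$ with the following property. Let $Q$ be a box of size $r\ge r_0$ in a bounded rectangle $\Lambda$. If $\delta$ is a random element of $\mathcal W(Q)$ with $|v_\Lambda+\delta|\le1$ on $Q$, then
\[
\E\sup_Q|\delta|^2\lesssim r^{-5}+r\|\D\delta\|_Q^2.
\]
\end{proposition}

\begin{proof}
Take $r_0=8/\eta$ and $s=r^{-5/2}$. Fix two boxes $Q^\pm\subset Q$ of size $\eta r/8$, one adjacent to each lateral side of $Q$. Fix also a finite $\eta/4$-net $\mathcal N$ of the unit sphere. Let $E$ be the event that, for some $\theta\in\mathcal N$, the inequality $|v_\Lambda+s\theta|\le1+\eta s$ holds throughout $Q^+$ or throughout $Q^-$. By Lemma \ref{lem:contact}, $\P(E)\lesssim\exp(-c\sqrt r)\lesssim r^{-5}$.

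For a fixed outcome, let $\ell$ be given by \eqref{eq:sob} for $\varphi=\delta$. Put $M=\sup_Q|\delta-\ell|$ and $A=\sup_Q|\ell|$, and suppose that $A\ge s$ and $M\le\eta A/2$. The value $A$ is attained at an endpoint $x_*$ of the spatial interval. Let $Q^*\in\{Q^+,Q^-\}$ be the box adjacent to it. The slope of $\ell$ is at most $2A/r$, so $|\ell-\ell(x_*)|\le\eta A/4$ on $Q^*$. Choose $\theta\in\mathcal N$ with $|\ell(x_*)-A\theta|\le\eta A/4$. Then $|\delta-A\theta|\le\eta A$ on $Q^*$, and so $|v_\Lambda+A\theta|\le1+\eta A$ there. Since
\[
v_\Lambda+s\theta=(1-s/A)v_\Lambda+(s/A)(v_\Lambda+A\theta),
\]
the event $E$ occurs.

Outside $E$ we therefore have $A\le s+2M/\eta$, and so $\sup_Q|\delta|\lesssim s+M$. On $E$ we use $|\delta|\le2$. The result follows from \eqref{eq:sob}.
\end{proof}

\section{Locality and the linear equation}\label{s:local}

\subsection{Locality}

Let $R\ge1$. We say that two rectangles $\Lambda,\Lambda'$ are \emph{$R$-close at $z\in\overline\Lambda$} if $\Lambda\cap Q_R(z)=\Lambda'\cap Q_R(z)$ and each of them contains a box of size $R$.

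\begin{proposition}\label{prop:local}
If two bounded rectangles $\Lambda,\Lambda'$ are $R$-close at $z$, then
\[
\E\sup_{\Lambda\cap Q_1(z)}|v_\Lambda-v_{\Lambda'}|^2\lesssim R^{-5},\qquad\|w_\Lambda-w_{\Lambda'}\|^2_{\Lambda\cap Q_{R/4}(z)}\lesssim R^{-6}.
\]
\end{proposition}

\begin{proof}
Let $M(R)\le4$ be the supremum of the first expectation over all such $\Lambda,\Lambda',z$. For $R<2$ both estimates follow from Corollary \ref{cor:energy} and $M\le4$, so let $R\ge2$. Put $\delta=v_\Lambda-v_{\Lambda'}$. The rectangles are $R/2$-close at every point $z'$ of $\Lambda\cap Q_{R/2}(z)$, so $\E|\delta(z')|^2\le M(R/2)$. By \eqref{eq:cacc},
\begin{equation}\label{eq:energy}
\|\D\delta\|^2_{\Lambda\cap Q_{R/4}(z)}\lesssim R^{-1}M(R/2).
\end{equation}
If $r_0\le r\le R/4$, there is a box $Q$ of size $r$ with $\Lambda\cap Q_1(z)\subset Q\subset\Lambda\cap Q_{R/4}(z)$. Proposition \ref{prop:poin}, applied to $-\delta$, then gives
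\[
M(R)\le C_0\big(r^{-5}+(r/R)M(R/2)\big).
\]
Choose $r=\vartheta R$ with $\vartheta=\frac14\wedge(64C_0)^{-1}$. For $R\ge r_0/\vartheta$ we obtain
\[
R^5M(R)\le C+\tfrac12(R/2)^5M(R/2).
\]
By iteration, $R^5M(R)$ is bounded. This is the first estimate, and the second follows from \eqref{eq:energy}.
\end{proof}

Now let $\Lambda$ be a rectangle whose two intervals are unbounded, that is, the plane, a half-plane or a quarter-plane. Apply Proposition \ref{prop:local} to the rectangles $\Lambda\cap Q_j(z_0)$ and let $j\to\infty$. On bounded subsets of $\Lambda$, their optimal fields converge uniformly in mean square, and their optimal controls converge in $L^2$. The limit $(v_\Lambda,w_\Lambda)$ does not depend on $z_0$. Its law is therefore covariant under translations and under $x\mapsto-x$. Corollary \ref{cor:energy} and Proposition \ref{prop:local} extend to these rectangles by passing to the limit. The field in Theorem \ref{thm:cond} is $v_*=v_{\R^2}$.

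\subsection{Bulk, boundary and corner terms}

For a rectangle of either kind, define the locally integrable functions
\[
\varrho_\Lambda=\frac12\E|w_\Lambda|^2,\qquad m_\Lambda=-\frac1n\E[v_\Lambda\cdot w_\Lambda],\qquad\tilde m_\Lambda=-\frac{\E[|v_\Lambda|^2\,v_\Lambda\cdot w_\Lambda]}{2n(n+2)}.
\]
Let $p$ stand for one of $\varrho,m,\tilde m$. Put $\sigma=9/2$ if $p=\varrho$, and $\sigma=5/2$ otherwise. If $\Lambda,\Lambda'$ are $R$-close at $z$, then
\begin{equation}\label{eq:density}
\int_{\Lambda\cap Q_{R/4}(z)}|p_\Lambda-p_{\Lambda'}|\lesssim R^{3-\sigma}.
\end{equation}
Indeed, on this set Corollary \ref{cor:energy} and Proposition \ref{prop:local} give
\[
\|w_\Lambda\|+\|w_{\Lambda'}\|\lesssim R^{3/2},\qquad\|w_\Lambda-w_{\Lambda'}\|\lesssim R^{-3},\qquad\|v_\Lambda-v_{\Lambda'}\|\lesssim R^{3/2-5/2},
\]
and \eqref{eq:density} follows from the Cauchy--Schwarz inequality.

By translation invariance, $p_{\R^2}$ is a.e.\ equal to a constant $\bar p$. In the same way, the function associated with the half-plane $\{x>0\}$ has the form $\bar p+p^{\rm lat}(x)$.

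From now on,
\begin{equation}\label{eq:Lambda}
\Lambda=(0,S)\times(0,B),\qquad S=T\eps^{-4},\qquad B=b\eps^{-2},
\end{equation}
and $\eps$ is small.

\begin{proposition}\label{prop:linear}
There are constants $\kappa_0>0$ and $\kappa_1,\kappa_2,\kappa_3$, depending only on $n$, such that
\begin{equation}\label{eq:linear}
\Phi(\Lambda)=\kappa_0SB+\kappa_1S+\kappa_2B+\kappa_3+O(\eps^3).
\end{equation}
For $p=m$ and $p=\tilde m$, we have $p^{\rm lat}\in L^1(0,\infty)$ and
\begin{equation}\label{eq:layer}
\int_\Lambda\big|p_\Lambda(t,x)-\bar p-p^{\rm lat}(x)-p^{\rm lat}(B-x)\big|\,\d t\,\d x=O(\eps^{-2}).
\end{equation}
\end{proposition}

\begin{proof}
Fix a corner of $\Lambda$. In this proof, let $t$ and $x$ denote the distances to the two sides that meet at this corner. The half-plane bounded by the lateral side carries the function $\bar p+p^{\rm lat}(x)$, by reflection symmetry. The half-plane bounded by the initial or terminal side carries a function $\bar p+p^{\rm hor}(t)$. Write the function carried by their intersection, a quarter-plane, as
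\[
\bar p+p^{\rm lat}(x)+p^{\rm hor}(t)+p^{\rm cor}(t,x).
\]
The three nonconstant terms are integrable on bounded sets, by Corollary \ref{cor:energy}.

At a point with $x\ge R$, the lateral half-plane is $R$-close to the plane, and the quarter-plane is $R$-close to the other half-plane. At a point with $t\ge R^2$, the same holds with the two half-planes exchanged. We apply \eqref{eq:density} at a bounded number of points and obtain, for $R\ge1$,
\begin{equation}\label{eq:shells}
\begin{gathered}
\int_R^{2R}|p^{\rm lat}|\lesssim R^{1-\sigma},\qquad\int_{R^2}^{4R^2}|p^{\rm hor}|\lesssim R^{2-\sigma},\\
\int_{\{R\le\sqrt t\vee x<2R\}}|p^{\rm cor}|\lesssim R^{3-\sigma}.
\end{gathered}
\end{equation}
At each point of the quarter $\Lambda_c=\{t<S/2,\ x<B/2\}$, the rectangle $\Lambda$ is $cB$-close to the quarter-plane. Hence
\begin{equation}\label{eq:quarter}
\int_{\Lambda_c}\big|p_\Lambda-\bar p-p^{\rm lat}-p^{\rm hor}-p^{\rm cor}\big|\lesssim B^{3-\sigma}.
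\end{equation}

Take $p=\varrho$, so that $\sigma=9/2$. Summing \eqref{eq:shells} over dyadic $R$ shows that all three terms are integrable. Since $S\asymp B^2$, it also gives
\[
\int_{\Lambda_c}\varrho_\Lambda=\frac{SB}4\bar\varrho+\frac S2\int_0^\infty\varrho^{\rm lat}+\frac B2\int_0^\infty\varrho^{\rm hor}+\int_{(0,\infty)^2}\varrho^{\rm cor}+O(B^{-3/2}).
\]
Adding the four quarters proves \eqref{eq:linear}, because $\Phi(\Lambda)=\int_\Lambda\varrho_\Lambda$. The disjoint shifts in Step 1 of the proof of Lemma \ref{lem:contact}, now placed in all of $\Lambda$, give $(1+q)^{\lfloor S\rfloor\lfloor B\rfloor}\nu_\Lambda(K)\le1$. Thus $\kappa_0>0$.

Take $p=m$ or $\tilde m$, so that $\sigma=5/2$. By \eqref{eq:shells}, $p^{\rm lat}$ and $p^{\rm hor}$ are integrable. The integral of $|p^{\rm hor}|$ over $\Lambda_c$ is $O(B)$. The integrals of $|p^{\rm cor}|$ and $|p^{\rm lat}(B-x)|$ over $\Lambda_c$ are $O(B^{1/2})$. So \eqref{eq:layer} follows from \eqref{eq:quarter}.
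\end{proof}

\subsection{Positivity of the counterterm}

For a function $\varphi$ on $\Lambda$, let $\varphi_k(t)\in\R^n$ be its coefficients in the basis $\sqrt{2/B}\sin(k\pi x/B)$, and let $\lambda_k=(k\pi/B)^2$. For the rest of the paper we write $(v,w)=(v_\Lambda,w_\Lambda)$. Then
\begin{equation}\label{eq:modes}
\d v_k=(-\lambda_kv_k+w_k)\,\d t+\d W_k,\qquad v_k(0)=0,
\end{equation}
where the $W_k$ are independent Brownian motions in $\R^n$.

\begin{lemma}\label{lem:positive}
We have $\bar m\ge n/(16\pi^2)$.
\end{lemma}

\begin{proof}
By It\^o's formula,
\[
c_k:=-\int_0^S\E[v_k\cdot w_k]\,\d t=\frac{nS}2-\lambda_k\int_0^S\E|v_k|^2\,\d t-\frac12\E|v_k(S)|^2.
\]
The right side vanishes if $v$ is replaced by $Z_\Lambda$. If $Y$ is a continuous linear functional of $Z_\Lambda$, Anderson's inequality shows that $\P\{Z_\Lambda\in K\mid Y=y\}$ is a nonincreasing function of $|y|$. Conditioning on $K$ therefore does not increase $\E Y^2$. Since $v$ has law $\mu_\Lambda$, it follows that $c_k\ge0$ for every $k$.

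Moreover, $\sum_kc_k=n\int_\Lambda m_\Lambda$ and $\sum_k|v_k(t)|^2\le B$. Keeping only the terms with $k\le k_0$, we get
\[
n\int_\Lambda m_\Lambda\ge\frac{nSk_0}2-\lambda_{k_0}SB-\frac B2.
\]
Take $k_0=\lfloor nB/(4\pi^2)\rfloor$, divide by $nSB$, and let $\eps\to0$ using \eqref{eq:layer}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:cond}}\label{s:proofs}

\subsection{Rescaling}

Fix $h\in\mathcal A$. For $\eps\le1$, the tube event is unchanged if $f$ is modified outside the ball of radius $\|h\|_\infty+2$. We may thus assume that $f$ has compact support. For a function $\varphi$ on $\Gamma$, write $\varphi^\eps(t,x)=\varphi(\eps^4t,\eps^2x)$. This is a function on the rectangle $\Lambda$ of \eqref{eq:Lambda}. Put
\[
\begin{gathered}
V=\eps^{-1}(u-h)^\eps,\qquad g=Lh-f(h),\qquad g_\eps=\eps^3g^\eps,\\
F(z,y)=\eps^3\big[f(h^\eps(z)+\eps y)-f(h^\eps(z))\big].
\end{gathered}
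\]
We write $F(\varphi)$ for $z\mapsto F(z,\varphi(z))$. With the white noise $\xi=\eps^3\dot W^\eps$, we have
\begin{equation}\label{eq:V}
V=Z_\Lambda+G_\Lambda(F(V)-g_\eps),\qquad\pi_\eps(h)=\P\{V\in K\}.
\end{equation}
The area of $\Lambda$ is $bT\eps^{-6}$, and $|F(z,y)|\lesssim\eps^4$ for $y\in\B$. Hence
\begin{equation}\label{eq:sizes}
\tfrac12\|g_\eps\|^2=I(h),\qquad\|w\|\lesssim\eps^{-3},\qquad\|F(\varphi)\|\lesssim\eps\quad\text{if }\varphi\in K\text{ a.s.}
\end{equation}
Since $-w$ has the same law as $w$, we also have $\ip w{g_\eps}=0$.

The first order correction to $\Phi(\Lambda)$ is $\Theta_\eps=-\ip w{F(v)}$. Define
\[
\gamma_0=\bar m,\qquad\gamma_1=2\int_0^\infty m^{\rm lat}(x)\,\d x,\qquad\gamma_2=\bar{\tilde m}.
\]

\begin{lemma}\label{lem:Theta}
As $\eps\to0^+$,
\[
\Theta_\eps=\frac{\gamma_0}{\eps^2}\int_\Gamma(\dv f)(h)+\gamma_1T(\dv f)(0)+\gamma_2\int_\Gamma(\Delta\dv f)(h)+o(1).
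\]
\end{lemma}

\begin{proof}
Uniformly for $z\in\Lambda$ and $y\in\B$,
\[
F(z,y)=\sum_{k=1}^3\frac{\eps^{3+k}}{k!}f^{(k)}(h^\eps(z))[y,\dots,y]+o(\eps^6).
\]
The remainder contributes $o(1)$ to $\Theta_\eps$, because $\E\int_\Lambda|w|\lesssim\eps^{-6}$. Denote components by superscripts, and let $\delta_{ij}$ be the Kronecker symbol. The orthogonal invariance in Proposition \ref{prop:opt} gives, a.e.\ on $\Lambda$,
\begin{gather*}
\E[w^iv^j]=-m_\Lambda\delta_{ij},\qquad\E[w^iv^jv^k]=0,\\
\E[w^iv^jv^kv^l]=-2\tilde m_\Lambda(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{gather*}
The scalar factors are identified by taking traces. Therefore
\[
\Theta_\eps=\eps^4\int_\Lambda(\dv f)(h^\eps)\,m_\Lambda+\eps^6\int_\Lambda(\Delta\dv f)(h^\eps)\,\tilde m_\Lambda+o(1).
\]
Insert \eqref{eq:layer}, at a cost $O(\eps^2)$. The constants $\bar m$ and $\bar{\tilde m}$ produce the two integrals over $\Gamma$. The terms with $\tilde m^{\rm lat}$ are $O(\eps^6S)=O(\eps^2)$. The terms with $m^{\rm lat}$ equal
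\[
\int_0^T\!\!\int_0^B\big[(\dv f)(h(t,\eps^2x))+(\dv f)(h(t,b-\eps^2x))\big]m^{\rm lat}(x)\,\d x\,\d t.
\]
As $h$ vanishes on the lateral sides, this tends to $\gamma_1T(\dv f)(0)$ by dominated convergence.
\end{proof}

\subsection{Stability}

The next lemma shows that little can be gained by departing from the control $w$.

\begin{lemma}\label{lem:stable}
Let $w'$ be an admissible control on $\Lambda$ with field $v'$, and put $\delta=v'-v$. Then
\[
|\ip w{F(v')-F(v)}|+|\ip{L\delta}{g_\eps}|\le o(1)\,(1+\|L\delta\|),
\]
where $o(1)$ depends neither on $w'$ nor on the filtered probability space.
\end{lemma}

\begin{proof}
Note that $\delta=G_\Lambda(w'-w)\in\mathcal W_0(\Lambda)$ and $|\delta|\le2$. Write $F(z,y)=\eps^4a(z)y+F_2(z,y)$, where $a=f'(h^\eps)$ is the Jacobian matrix. The function $F_2(z,\cdot)$ is Lipschitz on $\B$ with constant $O(\eps^5)$.

\emph{The nonlinear part.} Cover $\Lambda$, up to a null set, by boxes of size $r=\eps^{-2/3}$ that lie in $\Lambda$ and overlap at most four times. Proposition \ref{prop:poin} and \eqref{eq:maxreg} give
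\[
\|\delta\|^2\lesssim\eps^{-6}r^{-5}+r^4\|L\delta\|^2=\eps^{-8/3}(1+\|L\delta\|^2).
\]
Hence
\[
|\ip w{F_2(v')-F_2(v)}|\lesssim\eps^5\|w\|\,\|\delta\|\lesssim\eps^{2/3}(1+\|L\delta\|).
\]

\emph{The linear part.} By \eqref{eq:GN}, $h_x\in L^4(\Gamma)$. Since $f\in C^3$, it follows that $\D(f'(h))\in L^2(\Gamma)$. After rescaling,
\[
\int_\Lambda|\D a|^2+\int_\Lambda|a_x|^4\lesssim\eps^2.
\]
Let $\varphi=a\delta$. Then $\varphi_t=a\delta_t+a_t\delta$ and $\varphi_{xx}=a\delta_{xx}+2a_x\delta_x+a_{xx}\delta$. By H\"older's inequality, \eqref{eq:GN} and \eqref{eq:maxreg}, $\E\int|a_x|^2|\delta_x|^2\lesssim\eps\|L\delta\|$. So $\varphi$ is a bounded adapted element of $\mathcal W_0(\Lambda)$, with $\|\D\varphi\|\lesssim1+\|L\delta\|$.

Each $\varphi_k$ is absolutely continuous in time. Apply the product rule to $v_k\cdot\varphi_k$, using \eqref{eq:modes}. Taking expectations and summing over $k$ gives
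\[
\ip w\varphi=\E\int_0^Bv(S,x)\cdot\varphi(S,x)\,\d x-\ip v{\varphi_t+\varphi_{xx}}.
\]
Since $|v|\le1$, we have $\|v\|\lesssim\eps^{-3}$, and thus
\[
\eps^4|\ip w{a\delta}|\lesssim\eps^4\big(B+\eps^{-3}\|\D\varphi\|\big)\lesssim\eps(1+\|L\delta\|).
\]

\emph{The term with $g$.} Let $\tilde g\in C_c^\infty(\Gamma;\R^n)$ and $\tilde g_\eps=\eps^3\tilde g^\eps$. Then $|\D\tilde g_\eps|\le C_{\tilde g}\,\eps^7$. Integrating by parts and using $|\delta|\le2$, we get
\[
|\ip{L\delta}{g_\eps}|\le C'_{\tilde g}\,\eps+\|L\delta\|\Big(\int_\Gamma|g-\tilde g|^2\Big)^{1/2}.
\]
The last factor can be made arbitrarily small, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
In view of Proposition \ref{prop:linear} and Lemmas \ref{lem:positive} and \ref{lem:Theta}, it suffices to show that
\begin{equation}\label{eq:goal}
-\log\pi_\eps(h)=\Phi(\Lambda)+\Theta_\eps+I(h)+o(1).
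\end{equation}

We begin with the upper bound. For continuous $\psi$, the equation $\varphi=\psi+G_\Lambda(F(\varphi)-g_\eps)$ has a unique continuous solution $\varphi=\mathcal S(\psi)$, because $F$ is Lipschitz in $y$. The map $\mathcal S$ is continuous, and $\pi_\eps(h)=\nu_\Lambda(\mathcal S^{-1}K)$ by \eqref{eq:V}. The field of the control $w+g_\eps-F(v)$ is mapped by $\mathcal S$ to $v$, which lies in $K$. By Lemma \ref{lem:follmer}(a) and \eqref{eq:sizes},
\begin{equation}\label{eq:upper}
-\log\pi_\eps(h)\le\tfrac12\|w+g_\eps-F(v)\|^2=\Phi(\Lambda)+\Theta_\eps+I(h)+O(\eps).
\end{equation}
In particular, $\pi_\eps(h)>0$.

For the lower bound we work under $\P_\eps=\P(\,\cdot\mid V\in K)$. Lemma \ref{lem:follmer}(b) provides $\beta$ such that $\tilde\xi=\xi-\beta$ is a white noise and $\frac12\|\beta\|^2\le-\log\pi_\eps(h)$. By \eqref{eq:V},
\[
w'=\beta+F(V)-g_\eps
\]
is an admissible control for $\tilde\xi$, with field $V$. Let $(v,w)$ now be the optimal pair for $\tilde\xi$. Its law is the same as before, by Proposition \ref{prop:opt}. Put $\delta=V-v$, so that $L\delta=w'-w$. By \eqref{eq:VI}, the excess cost of $w'$ satisfies
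\[
\mathcal E_\eps:=\tfrac12\|w'\|^2-\Phi(\Lambda)=\ip w{L\delta}+\tfrac12\|L\delta\|^2\ge\tfrac12\|L\delta\|^2.
\]
Since $\beta=w+L\delta+g_\eps-F(V)$, Lemma \ref{lem:stable} and \eqref{eq:sizes} give
\begin{align*}
-\log\pi_\eps(h)&\ge\Phi(\Lambda)+\ip w{L\delta}-\ip w{F(V)}+\tfrac12\|L\delta+g_\eps-F(V)\|^2\\
&\ge\Phi(\Lambda)+\Theta_\eps+I(h)+\mathcal E_\eps-o(1)\big(1+\sqrt{\mathcal E_\eps}\big).
\end{align*}
Comparing this with \eqref{eq:upper}, we conclude that
\begin{equation}\label{eq:excess}
\mathcal E_\eps\to0,
\end{equation}
and \eqref{eq:goal} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:OM}}

\begin{proof}
If $\dv f$ is constant, then $I(h)$ is the only term of \eqref{eq:main} that depends on $h$. This proves (1). In general, \eqref{eq:main} gives
\begin{equation}\label{eq:ratio}
\lim_{\eps\to0^+}\eps^2\log\frac{\pi_\eps(h')}{\pi_\eps(h)}=\gamma_0\int_\Gamma\big[(\dv f)(h)-(\dv f)(h')\big].
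\end{equation}
Choose $z\in\Gamma$ and $y\in\R^n$ such that $(\dv f)(h(z))-(\dv f)(y)$ is nonzero in case (2), and positive in case (3). Let $\chi\in C_c^\infty(\Gamma;[0,1])$ be supported in a small disc around $z$, and equal to $1$ on all but a small proportion of that disc. Then $h'=(1-\chi)h+\chi y$ belongs to $\mathcal A$. By continuity, the integral in \eqref{eq:ratio} has the same sign as $(\dv f)(h(z))-(\dv f)(y)$. Since $\gamma_0>0$, this proves (2) and (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:cond}}

\begin{proof}
Apply Lemma \ref{lem:follmer}(a), with $A=K$, to the control $w'$ from the proof of Theorem \ref{thm:main}. It shows that the law of $V$ under $\P_\eps$ has relative entropy at most $\mathcal E_\eps$ with respect to $\mu_\Lambda$. The first assertion follows from \eqref{eq:excess} and scaling.

By Pinsker's inequality, these two laws are at total variation distance $o(1)$. It therefore suffices to prove the second assertion for $v_\Lambda(z_\eps+\cdot)$, where $z_\eps=(\eps^{-4}t_0,\eps^{-2}x_0)$. This field has the law of $v_{\Lambda-z_\eps}$. At any fixed point, the rectangle $\Lambda-z_\eps$ is $R_\eps$-close to the plane, with $R_\eps\to\infty$. By Proposition \ref{prop:local}, $v_{\Lambda-z_\eps}$ converges to $v_*=v_{\R^2}$ locally uniformly in mean square.
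\end{proof}

\end{document}
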